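# A constant-factor approximation for guarding simple polygons from the boundary

Claude

*Autonomous unpublished manuscript*

## Abstract

We give deterministic polynomial-time constant-factor approximation algorithms for the art gallery problem in simple polygons with vertex guards, edge guards, or guards anywhere on the perimeter. This proves a 1987 conjecture of Ghosh and answers a question of King and Kirkpatrick, whose ratio was O(log log OPT). We also prove that the standard linear program for vertex guards has unbounded integrality gap, so ε-nets alone cannot give a constant ratio.

## 1. Introduction

Let P be a closed simple polygon with vertex set V, where |V| = n. A point p *sees* q if the segment pq lies in P. A point sees a set if it sees some point of that set. We want the fewest guards such that every point of a target set T sees a guard. The classical case is T = P.

### Previous results

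Ghosh [10] gave O(log n)-approximations for vertex and edge guards, and conjectured that constant ratios are possible. Both problems are APX-hard [8].

King and Kirkpatrick [11] obtained ratio O(log log OPT) for vertex guards, and for any finite set of boundary candidates containing V. They did so by constructing ε-nets of size O((1/ε) log log(1/ε)), and they asked whether a constant ratio is possible. For unrestricted perimeter guards their algorithm is only pseudopolynomial. It uses a discretization of Deshpande et al., in which Bonnet and Miltzow [5] later found a mistake.

A preprint of Bhattacharya, Ghosh and Pal [4] claims ratio 18 for guarding V or ∂P, and 27 for guarding P, with vertex or edge guards. Ashur, Filtser and Katz [1] report that its algorithm for guarding P relies on a false statement and that Ghosh's conjecture remains open. They do not dispute the case T = V. They prove the conjecture, with ratio 2+ε, for vertex guards in polygons weakly visible from an edge. Nothing below depends on [4].

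### New results

**Theorem 1.** For simple polygons with rational coordinates, each of the following problems has a deterministic O(1)-approximation algorithm whose running time is polynomial in the input length.

- **(a)** Guard T using points of a given finite set G with V ⊆ G ⊆ ∂P. Here T is P, ∂P, or a given finite subset of P.
- **(b)** Guard such a set T using edges of P.
- **(c)** Guard P using arbitrary points of ∂P.

No general position is assumed. The constant is large and we do not optimize it.

A *fractional cover* assigns nonnegative weights to the vertices so that every point of P sees weight at least 1.

**Theorem 2.** For every k there is a simple polygon whose minimum number of vertex guards exceeds k/8 times the minimum weight of a fractional cover. In particular, vertex ε-nets of size O(1/ε) do not always exist.

### Method

We start from the terrain algorithm of Elbassioni, Matijević, Mestre and Ševerdija [9]. There, a fractional cover decides from which side each point is guarded. Each one-sided problem is then rounded without loss, because the "order claim" of [3] lets a leftmost guard stand in for the others.

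Our Lemma 1 is an order claim for polygons. Lemma 4 extends the left/right split and the leftmost guard to all points that see a given diagonal. A fractional cover tells us where to draw diagonals.

Points that see no diagonal cannot in general be handled at a cost proportional to the fractional cover, by Theorem 2. However, they fall into independent subproblems, each with only O(log log n) boundary pieces. In each subproblem we guess some guards and then round a second fractional cover.

Cutting the boundary into pieces and placing guards at extreme points of the pieces follows [11].

## 2. Preliminaries

Orient ∂P counterclockwise and write [a,b] for the arc from a to b. The words "first" and "last", and the symbol <, refer to order along the arc under discussion. Let γ(a,b) be the shortest path from a to b in P. We use the following standard facts.

**(F1)** Shortest paths are unique and bend only at vertices. Two paths in P whose ends alternate on ∂P intersect.

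**(F2)** If p sees a and b, then p sees every point of γ(a,b).

**(F3)** The boundary points not seen by p form finitely many maximal open *hidden arcs*. One end of each hidden arc, its *near end*, is a vertex of P and lies on the segment from p to the other end.

**(F4)** If p is interior, then as we traverse the boundary points seen by p, their direction from p turns weakly monotonically through one full turn.

Fix p ∈ P. We define a measure α on ∂P, and a point w\* for each visible boundary point w ≠ p.

- If p is interior, α(I) is the total angle of the rays from p whose first boundary point lies in I. The point w\* is the first boundary point on the ray from p directed away from w.
- If p ∈ ∂P, then α is a point mass 2π at p, and w\* = p.

In both cases α has total mass 2π and is carried by visible points. Moreover:

**(A1)** Both closed arcs between w and w\* have mass at least π.

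**(A2)** Four distinct points never occur in the cyclic order w₁\*, w₁, w₂, w₂\*.

For p ∈ ∂P both statements are trivial. For interior p, (A1) follows from (F4). In the order excluded by (A2), the arcs [w₁\*,w₁] and [w₂,w₂\*] would carry all the mass. Then w₁ and w₂ would have the same direction from p, giving w₁\* = w₂\*.

Every statement below has a mirror image, obtained by reversing the orientation.

**Lemma 1 (order claim).** Let a ≤ g ≤ x ≤ h ≤ b along [a,b], with x ∈ γ(a,b). Then x ∈ γ(g,h). Hence every point that sees g and h sees x.

*Proof.* Assume g < x < h. By (F1), γ(g,h) meets both γ(a,x) and γ(x,b). The part of γ(a,b) between the two meeting points contains x, and by uniqueness it is part of γ(g,h). Now apply (F2). ∎

**Lemma 2.** Let (z,w) be an arc hidden from p with near end w. Then w ∈ γ(a,c) for all a ∈ [z,w] and c ∈ [w,w\*].

*Proof.* The segment zw\* is a shortest path through w. Since w\* is visible, z, w, w\* occur in this cyclic order. Apply Lemma 1. ∎

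A finite set M ⊂ ∂P of at least two *marks* cuts ∂P into closed arcs called *pieces*. Suppose p sees no mark. Between two consecutive pieces seen by p lies a hidden arc, which we call a *gap*. Its near end is either the last visible point of the earlier piece or the first visible point of the later one.

For a piece f = [u,v] and a mark a, define:

- λ(f,a), the last point of f that lies on γ(u,a);
- ρ(f,a), the first point of f that lies on γ(v,a).

Both points belong to V ∪ M, because a shortest path passing through an interior point of an edge runs along that edge. Both lie on γ(u,v), by Lemma 1.

**Lemma 3.** Suppose p sees no mark, and the gap preceding f has its near end w in f. Let a ∈ [w,w\*] be a mark such that p sees a point y ∈ [w,a] outside f. Then p sees λ(f,a).

*Proof.* Write f = [u,v] and x = λ(f,a). Lemma 2 gives w ∈ γ(u,a), so u ≤ w ≤ x ≤ y ≤ a. Since x ∈ γ(u,a) and p sees w and y, Lemma 1 applies. ∎

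## 3. Two geometric lemmas

A *diagonal* is a segment between two boundary points whose relative interior lies in the interior of P.

**Lemma 4 (guarding through a diagonal).** Let AB be a diagonal, and let F = [A,B] be cut into t pieces by a set M ⊂ F of marks containing A and B. There are at most 5t+1 guards in V ∪ M such that every point that sees AB, but no guard, sees at most three pieces of F.

*Proof.* For a piece f = [u,v] and c ∈ f, let x_f(c) be the last point of [A,u] that lies on γ(A,c). This point belongs to V ∪ M. Let left(f) be the first of the points x_f(c), over all c ∈ f. Define right(f) symmetrically, using B.

The guards are the marks together with λ(f,B), ρ(f,A), left(f) and right(f), for all pieces f of F.

Suppose p sees AB but no guard, and sees at least four pieces of F. Let f₁, f₂, f₃, f₄ be the first four. Since p sees neither A nor B, it is not on the line AB. Let P′ be the polygon bounded by F and AB.

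*Case 1: p ∉ P′.* Let w be the near end of the gap between f₂ and f₃. The segment pw crosses AB. So the segment pw\* does not, and w\* ∉ F. If w ∈ f₃, Lemma 3 with a = B and y ∈ f₄ shows that p sees λ(f₃,B). If w ∈ f₂, then symmetrically p sees ρ(f₂,A). Either is a contradiction.

*Case 2: p ∈ P′.* Work in P′, where visibility and shortest paths agree with those in P. Let y₁ and y₂ be the first and last points of F seen by p.

The hidden arc containing A runs from an interior point of the edge BA to y₁. By (F3), its near end is y₁. So the ray from p through y₁ meets AB, the opposite ray does not, and y₁\* ∈ F. Symmetrically, y₂ is the near end of the hidden arc containing B, and y₂\* ∈ F.

By (A2), the order y₁ < y₁\* < y₂\* < y₂ is impossible, so y₂\* ≤ y₁\*. Hence f₂ ⊆ [y₁,y₁\*] or f₃ ⊆ [y₂\*,y₂]. The two cases are symmetric, so assume the first and put f = f₂.

Lemma 2 gives y₁ ∈ γ(A,c) for every c ∈ f. Therefore x_f(c) ≥ y₁ for every c ∈ f. Choose a visible point c₀ ∈ f. Since y₁ ≤ x_f(c₀) ≤ c₀, Lemma 1 shows that p sees x_f(c₀).

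Write left(f) = x_f(c₁). This point lies on γ(A,c₁), and

A ≤ y₁ ≤ left(f) ≤ x_f(c₀) ≤ c₁.

By Lemma 1, p sees left(f), a contradiction. ∎

Now let M be any set of marks. For a piece f define the *candidates*

K_f = {λ(f,a), ρ(f,a) : a ∈ M}.

They include both ends of f. Call f *exceptional for p* if p sees f but no point of K_f. The *proxies* of a point g ∈ f are the last candidate at or before g and the first candidate at or after g. Finally, fix a mark r and put

S₀(M) = M ∪ {λ(f,r), ρ(f,r) : f a piece}.

**Lemma 5 (proxies).**

- (a) If p sees g ∈ f and f is not exceptional for p, then p sees a proxy of g.
- (b) If p sees no point of S₀(M), then at most 12 pieces are exceptional for p.

*Proof.* (a) The point p sees some h ∈ K_f. One proxy lies between g and h, and it lies on the shortest path between the ends of f. Apply Lemma 1.

(b) Order ∂P linearly, starting at r. Let f₁, …, f_s be the pieces seen by p, and let wᵢ be the near end of the gap between fᵢ and fᵢ₊₁. Call i *early* if wᵢ < wᵢ\*, and *late* otherwise. By (A2), a late index is never followed by an early one.

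Let 2 ≤ i ≤ s−2. If i is late and wᵢ ∈ fᵢ₊₁, then r ∈ [wᵢ,wᵢ\*]. Lemma 3, with y ∈ fᵢ₊₂, would then show that p sees λ(fᵢ₊₁,r). So a late index has wᵢ ∈ fᵢ. Symmetrically, an early index has wᵢ ∈ fᵢ₊₁.

Consequently, for 3 ≤ i ≤ s−2, the piece fᵢ contains wᵢ₋₁ or wᵢ. Indeed, either i−1 is early, or both i−1 and i are late.

Call the pair fᵢ, fᵢ₊₁ *heavy* if α(fᵢ) + α(fᵢ₊₁) ≥ π. These sums add up to at most 4π, so there are at most four heavy pairs.

Let 3 ≤ i ≤ s−2, with fᵢ in no heavy pair. By symmetry assume that w = wᵢ₋₁ lies in fᵢ. Let a be the last point of fᵢ₊₁. Then α([w,a]) < π, so a ∈ [w,w\*] by (A1). By Lemma 3, p sees λ(fᵢ,a), and fᵢ is not exceptional. At most 4 + 8 pieces remain. ∎

## 4. Decomposition into rooms

Noncrossing diagonals, called *doors*, cut P into subpolygons called *rooms*. A point that sees no door is *confined*. It sees exactly the same points in P as in its own room.

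Suppose all door ends are marks. Then each piece belongs to one room. Counting pieces, and each door twice, gives

Σ_R |M ∩ R| = |M| + 2·(number of doors) = O(|M|).  (1)

All constructions in this section take polynomial time. Their guards and door ends lie in V ∪ M.

**Lemma 6.** Given m marks and an integer L ≥ 1, there are at most 4m/L doors such that every room has at most three doors, and at most 2L+7 marks after the door ends are marked.

*Proof.* This is a standard tree partition. Triangulate P with vertex set V ∪ M, and assign each mark to one incident triangle. The dual tree has degrees and node weights at most three. Root it at a leaf.

Working upward, cut the edge above a node whenever the node and the part still attached below it have weight at least L. This makes c ≤ m/L cuts, and leaves components of weight at most 2L+1.

The smallest subtree containing the cut edges has at most c nodes of degree three. Cut all edges at these nodes too. A component incident to three or more cut edges contains such a node, so it is a single triangle.

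The cut edges give the doors. Every mark of a room is either assigned to one of its triangles or is one of its at most six door ends. ∎

**Lemma 7.** Suppose all door ends lie in M and every room has at most three doors. There are O(|M|) guards such that every point that sees a door, but no guard, sees at most three pieces in each room.

*Proof.* For every room R and every door of R, apply Lemma 4 to the side of that door containing R, with marks M ∩ R. By (1), this uses O(|M|) guards.

If p sees a piece of R and some door, then the two sightlines together meet a door of R. So Lemma 4 applies. ∎

**Lemma 8.** Given m marks, there are O(m log m) guards such that every point seeing no guard sees at most 12 pieces.

*Proof.* Make the marks guards, and stop if m ≤ 12. Otherwise form the weighted dual tree of Lemma 6. The heaviest branch at a centroid has weight between (m−3)/3 and m/2. Cut along the corresponding diagonal and mark its ends. Apply Lemma 4 to both sides, and recurse in both subpolygons.

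The subpolygons have m₁ and m₂ marks, where

4 ≤ mᵢ ≤ 2m/3 + 3 ≤ 11m/12 and (m₁−4) + (m₂−4) ≤ m−4.

So there are O(log m) levels, each using O(m) guards.

Follow an unguarded point down the recursion. If it ever sees the cutting diagonal, then at the first such time Lemma 4 shows that it sees at most six pieces. Otherwise it is confined to a final subpolygon, which has at most 12 pieces. ∎

Call a point *rich* for M if it sees no mark and sees more than 36 pieces. If marks are added, a rich point either sees a new mark or remains rich.

**Lemma 9 (localization).** Given m marks, there are O(m) guards and a decomposition into rooms, with door ends added as marks, such that:

- each room has O(log m) marks, and these numbers sum to O(m);
- every rich point that sees no guard is confined, and is rich in its room.

*Proof.* Apply Lemma 6 with L = ⌈log₂ m⌉. If there are no doors, we are done. Otherwise let M′ be the set of door ends. Take the guards of Lemma 8 for M′, the guards of Lemma 7 for M ∪ M′, and all marks. Since |M′| = O(m/log m), these are O(m) guards.

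An unguarded point sees at most 12 pieces of M′, so it sees pieces in at most 12 rooms. If it sees a door, it sees at most three pieces of M ∪ M′ in each of these rooms, and so it is not rich. ∎

## 5. The algorithm

Let G be finite with V ⊆ G ⊆ ∂P. Since V guards P, we have OPT ≤ n.

### Marks from a fractional cover

We use the reweighting method of Brönnimann and Goodrich [6]. The weights play the role of a fractional cover, and the marks are their quantiles.

**Lemma 10.** Suppose every target p has an associated set E(p) ⊆ ∂P, and some set of k points of G meets all these sets. Then at most 6k ln|G| reweighting steps produce a set M ⊆ G of O(k) marks such that every E(p) contains a mark or meets more than 36 pieces.

*Proof.* Start with unit weights on G. Mark two fixed vertices and at most 72k quantile points, so that the interior of every piece has at most a 1/(72k) fraction of the weight. If some p violates the conclusion, double the weights on E(p) ∩ G and choose the marks afresh.

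Each step multiplies the total weight by at most 1 + 1/(2k), and doubles the weight of at least one of the k points. After t steps,

2^(t/k) ≤ |G| e^(t/(2k)).

Hence t ≤ 6k ln|G|. ∎

When k is unknown, we try k = 1, …, n in turn, abandoning any run that exceeds this bound.

### Polygons with few marks

**Lemma 11.** Suppose all targets are rich for a set M ⊆ G of μ marks, and k ≤ n points of G guard them. Then O(μ+k) points of G guarding them can be found in 2^(O(μ²)) times polynomial time.

*Proof.* Apply Lemma 6 with L = 1, and let N consist of M and the door ends. Then |N| = O(μ), and every room has at most nine marks. So a target that sees no point of N must see a door.

Let K be the union of the candidate sets K_f for N. Then |K| = O(μ²). For every subset X ⊆ K, do the following.

1. Discard the targets that see S₀(N) ∪ X.
2. For each remaining target p, let E(p) be the set of points that p sees on its exceptional pieces of N.
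3. Run Lemma 10 for these sets. If it fails, abandon X. Otherwise let M′ be its marks.
4. Form the union of S₀(N), X, M′, and the guards of Lemma 7 for the marks N ∪ M′.

We claim that every set formed in step 4 guards all targets. Suppose p is unguarded. By Lemma 5(b), E(p) lies in at most 12 rooms. Since p sees a door, Lemma 7 shows that E(p) meets at most 36 pieces of N ∪ M′. But E(p) contains no mark and meets more than 36 pieces of M′, a contradiction.

Now let X be the set of proxies of the k given guards, so |X| ≤ 2k. A target p that survives step 1 sees one of these guards, say g, but no proxy of g. By Lemma 5(a), g ∈ E(p). Thus step 3 succeeds with |M′| = O(k+1), and step 4 gives O(μ+k) guards. Return the smallest set formed. ∎

### Proof of Theorem 1(a)

First apply Lemma 10, with E(p) the set of all boundary points seen by p. This gives m = O(OPT) marks, which we make guards. All remaining targets are rich.

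Next apply Lemma 9 to P, and then once more to each resulting room, regarded as a polygon with its own marks. This uses O(m) guards. Each final room R has μ_R = O(log log n) marks, and Σ μ_R = O(m). Each remaining target is confined to a final room and is rich there.

Fix an optimal solution. Let k_R count its guards that lie in R but not on a door. These guards see all remaining targets in R, and Σ k_R ≤ OPT. Apply Lemma 11 in each room, with G ∩ R in place of G. The number of further guards is

O(Σ (μ_R + k_R)) = O(OPT).

*Running time.* The enumeration is polynomial, since 2^(O((log log n)²)) = n^(o(1)).

The guards λ and ρ come from shortest-path computations. To compute left(f) and right(f), note that the vertex sequence of γ(A,c) changes only where ∂P meets a line through two points of V ∪ M. So polynomially many points c suffice.

To find a violating target in Lemma 10, form the arrangement of lines through pairs of current vertices, marks and guards. Within a face of any dimension, it is constant which of these points are seen and which pieces are seen. Exceptional pieces are determined in the same way, since K ⊆ V ∪ N. It therefore suffices to test one point from each face contained in T, or each target if T is finite. All these lines pass through two points of G, so bit lengths stay polynomial. ∎

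### Proof of Theorem 1(b)

Take G = V, and replace each output vertex by an incident edge. Three adjustments are needed to compare with an optimal set of edges.

In Lemma 10, put the weights on edges and double those that meet E(p). Choose quantile edges and mark both ends of each. A target that sees a quantile edge is not a violator. The final quantile edges join the output, and the targets that see them are discarded. The edges doubled for a violator lie in at most 36 light pieces, so the same bound holds.

In Lemma 5(a), the proxies of an edge are the last candidate at or before its start and the first candidate at or after its end. No candidate is interior to an edge, so the proof is unchanged.

Finally, each edge belongs to one room, and a confined target sees only edges of its room. So Σ k_R ≤ OPT still holds. ∎

## 6. Arbitrary perimeter guards

Scale P to have integer coordinates in [0,2^β], with β ≥ 1. Let G_b be the set of points that divide each edge into 2^b equal parts, including the vertices. Bonnet and Miltzow [5] proved a rounding result for point guards under a general position assumption. For perimeter guards we need no such assumption.

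**Lemma 12.** There is an absolute constant c such that, if k boundary points guard P, then at most 8k points of G_(cβ) guard P.

*Proof.* Let 𝓛 be the set of lines through two vertices, and call their intersection points *nodes*. A *δ-cone* is a closed convex cone with apex at a vertex w, together with an *axis* ℓ ∈ 𝓛 through w, such that:

- the cone meets ℓ only at w;
- each of its rays makes an angle at most δ with ℓ.

A point of P in a δ-cone is within distance 2^(β+1)δ of the axis.

Choose integers b₁ < b₂ < b₃ < b₄, where b₁ is a sufficiently large constant multiple of β, and each later one is a sufficiently large constant multiple of its predecessor. Put δⱼ = 2^(β+2−bⱼ).

Let Sⱼ consist of the at most two grid neighbours of each given guard in each of the grids G_(b₁), …, G_(bⱼ). A guard on a grid is its own neighbour. Let Zⱼ be the closure of the part of P not seen by Sⱼ. Then Z₁ ⊇ Z₂ ⊇ Z₃ ⊇ Z₄, and Zⱼ is a polygonal set with rational vertices of O(bⱼ) bits. We repeatedly use the fact that nonzero distances and angles between points and lines of O(b) bits are at least 2^(−O(b)).

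**Claim.** Zⱼ is covered by finitely many δⱼ-cones.

By density, it suffices to cover the unseen points p that lie on no line of 𝓛. Such a point sees a given guard g on an edge e, but neither of its neighbours in G_(bⱼ). So the maximal visible arc [a,a′] containing g is interior to e and has length at most η = δⱼ/2 < 1.

By (F3), the two adjacent hidden arcs have near ends w on pa and w′ on pa′. These vertices are distinct, since p sees boundary points in every direction. As p is not on the line ww′, the triangle paa′ is nondegenerate.

Cross-sections of this triangle parallel to e have length at most η, while |ww′| ≥ 1. So w and w′ have different distances from the line of e. Say w is farther. Then w′ is within η of the segment wa, and the ray from w through w′ meets the line of e beyond a′. Therefore

0 < ∠gww′ ≤ ∠aww′ ≤ arcsin η ≤ δⱼ,

with g and a on the same side of the line ww′. The point p lies on the ray from w opposite to a. So it lies in a δⱼ-cone with axis ww′ that depends only on g, w and w′. This proves the claim.

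We now show in four steps that Z₄ is empty.

1. A δ₁-cone containing a node x ∈ P has apex x, because x is so close to the axis that it lies on it. Also, no ray of a δ₁-cone is parallel to a line of 𝓛. Hence, near x, the set Z₁ is a union of closed sectors, possibly none, that contain no direction of 𝓛. These sectors are at angle at least 2^(−O(b₁)) > δ₂ from all such directions.

2. A sector of Z₂ at x would lie within those sectors, and also be covered by δ₂-cones with apex x. This is impossible. So Z₂ contains no node, and is at distance at least 2^(−O(b₂)) from every node.

3. Suppose y ∈ Z₃ lies on ℓ ∈ 𝓛. It lies in a δ₃-cone and is not the apex, so the axis ℓ′ differs from ℓ. Since y is within 2^(β+1)δ₃ of ℓ′, the two lines are not parallel, and y is within 2^(O(β))δ₃ of the node ℓ ∩ ℓ′. This contradicts step 2. So Z₃ is at distance at least 2^(−O(b₃)) from all lines of 𝓛.

4. Every point of Z₄ is within 2^(β+1)δ₄ of a line of 𝓛. By step 3, there is no such point.

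Thus S₄ guards P, and |S₄| ≤ 8k. ∎

**Proof of Theorem 1(c).** Run the algorithm of part (a) with G = G_(cβ), storing the weights implicitly, as Efrat and Har-Peled [7] do for planar grids.

The number of reweighting steps is polynomial, because log|G| = O(β + log n). Each step doubles the weights on polynomially many boundary intervals. So the weights are constant on polynomially many runs of consecutive grid points, and quantiles can be computed in polynomial time. No other step inspects G. Lemma 12 gives the ratio. ∎

## 7. The integrality gap is unbounded

We adapt Shor's version of the Wiernik–Sharir construction for lower envelopes of segments [13; 12, §7.2]. We then sparsify at random, in the spirit of Balogh and Solymosi [2].

### Scenes

Fix an integer D ≥ 1. A *scene* consists of finitely many segments of negative slope and finitely many *groups*. A group consists of one point, its *hub*, and D *anchors*. These anchors lie on D different segments, to the right of the hub. The left end of a segment is its *viewer*.

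Segment ends, hubs and anchors are *special points*. They have distinct x-coordinates, except that segments may share a right end. We require:

**(S1)** A special point lies strictly below every segment spanning its x-coordinate, unless it is an end or an anchor of that segment.

**(S2)** Let a segment ℓ have viewer p and an anchor q whose group has hub g. Then g is to the right of p and of the earlier anchors of ℓ. Every special point with x-coordinate in (x(p), x(q)] lies strictly below the line pg, except for anchors of ℓ and points of this group.

These conditions survive small perturbations in which anchors move with their segments. They also survive scaling, translation, and the maps (x,y) ↦ (x, εy − cx) with ε > 0 and c ≥ 0.

The segments sharing a right end form a *fan*. In a *(t,m)-scene*, each segment has t anchors and each fan has m segments. A scene is *Λ-steep* if consecutive absolute slopes within each fan differ by a factor greater than Λ.

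**Lemma 13.** For all t ≥ 0, m ≥ 1 and Λ > 1, there is a nonempty Λ-steep (t,m)-scene.

*Proof.* Use induction on t, and within that on m. For t = 0, take one fan in which steeper segments extend farther left.

For t > 0, let 𝒜 be a Λ-steep (t,m−1)-scene. If m = 1, take instead one point, regarded as the end of an empty fan. By placing D copies side by side, assume that the number r of fans is divisible by D. Place 𝒜 in the strip 0 ≤ x ≤ 1, and let its fans end at x-coordinates x₁ < … < x_r.

Let ℬ be a Λ′-steep (t−1,r)-scene, and apply (x,y) ↦ (x, εy − x) to it. The slopes in any one fan become −sᵢ, where sᵢ = 1 + εaᵢ and aᵢ > Λ′aᵢ₊₁ > 0. For this fan we build an auxiliary picture.

Consider the lines ℓᵢ given by y = sᵢ(xᵢ − x). Let ξᵢ be the x-coordinate of ℓᵢ ∩ ℓᵢ₊₁. As ε → 0,

εξᵢ → −(xᵢ₊₁ − xᵢ)/(aᵢ − aᵢ₊₁).

Choose Λ′ large in terms of the xᵢ, and then choose ε small. Then 0 > ξ₁ > ξ₂ > … for every fan of ℬ. So every ℓᵢ contributes an edge to the lower envelope of these lines in the half-plane x < 0.

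Put an anchor inside each such edge, and divide the anchors into runs of D consecutive ones. Each run becomes a group. Place its hub slightly below the interior of its first edge, to the left of its first anchor. By concavity of the envelope:

(∗) If ℓᵢ has its anchor in a given run, then all hubs and anchors of earlier runs lie strictly below the line through that run's hub parallel to ℓᵢ.

Put a vertically flattened copy of 𝒜 along the x-axis in the strip. Shift each ℓᵢ slightly so that it passes through the i-th fan end, and stop it there. If the copy is flat enough, (∗) persists, (S1) holds within the picture, and the enlarged fans are Λ-steep.

Now shrink the picture into a tiny neighbourhood of the end of the chosen fan of ℬ. Shift the segments of that fan vertically, and adjust their right ends, so that they agree with the ℓᵢ. Do this for every fan of ℬ. Every segment now has t anchors, and every fan has m segments.

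The old instances of (S1) and (S2) in ℬ persist, with the new points taking the place of the nearby fan end. The instances inside a copy of 𝒜 persist because no other special point lies in its strip.

It remains to check (S2) for a new anchor. As the picture shrinks, the line pg tends to the line of the original segment. So (S1) for ℬ handles the points outside the picture, and (∗) handles those inside. ∎

### Proof of Theorem 2

Put D = 8k·4^(k+1), and take a (2k,1)-scene with N segments and h groups. Then 2kN = Dh and h ≥ 2k.

**Random selection.** Let each segment independently *select* a uniformly random k-subset of its 2k groups. Fix a set X of at most h/4 groups. On average, a segment has at most k/2 of its groups in X. So at least N/2 segments have at most k groups in X.

Each of these segments selects no group of X with probability at least 4^(−k). The expected number that select no group of X is therefore at least 4^(−k)N/2 = 8h. By the Chernoff bound, the number is at most 4h with probability at most e^(−h). There are at most 2^h sets X, so we can fix the selections so that:

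(∗∗) For every set X of at most h/4 groups, more than 4h segments select no group of X.

**Adjusting the sightlines.** Discard the right ends as special points. Give each segment an extra anchor q₀, in no group, immediately to the right of its viewer. This preserves (S2).

Consider a segment ℓ with viewer p. By (S2), its selected hubs have increasing slopes as seen from p. By (S1), these slopes are smaller than that of ℓ. Choose σ_ℓ strictly between the largest of them and the slope of ℓ.

For each anchor q of ℓ that has a selected hub of ℓ to its right, let g be the first such hub. Lower q to just below the line pg. Keep it close enough to that line that the points which (S2) places below pg are also strictly below the line pq. Do this for all segments.

Regard each special point as the top of an opaque downward ray, and let p look to the right with slopes at most σ_ℓ. Since points have only been lowered, (S2) shows that p sees its k selected hubs with positive clearance.

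Now consider a special point to the right of p that is neither an anchor of ℓ nor in a selected group of ℓ. We claim it is strictly hidden from p.

- If it precedes the last selected anchor of ℓ, it is blocked by the nearest selected anchor of ℓ to its left, or by q₀ if there is none.
- Otherwise, it either has slope greater than σ_ℓ, or is blocked by the last selected anchor, which is still on ℓ.

**The polygon.** Replace the rays by thin triangular spikes standing on a horizontal floor. Put the floor so low that, from each viewer, its q₀ hides all floor vertices to the right of q₀. Join the two ends of the floor to a very high vertex z. The resulting polygon is star-shaped from z.

Give each viewer p a tiny hook. The boundary now runs from the left foot of its spike through

p + (0,ε), then p + (ε, σ_ℓ ε), then p,

and on to the right foot. This restricts p to the prescribed directions.

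Take z high enough and then ε small enough. The vertex z sees everything except small regions beneath the hooks, which shrink to the viewers as ε → 0. A point in such a region sees the k selected hubs of that viewer. Indeed, its sightlines stay below the line of the overhanging edge, and they clear the other spikes by strictness.

Thus weight 1 on z and weight 1/k on every hub form a fractional cover. Its total weight is 1 + h/k ≤ 2h/k.

On the other hand, a vertex seen by the viewer of ℓ either belongs to a selected group of ℓ or is *private* to ℓ. The private vertices are its hook vertices, its anchors, and the two floor vertices between p and q₀. No vertex is private to two segments.

Suppose at most h/4 vertices guard the polygon, and let X be the set of groups they meet. By (∗∗), more than 4h viewers each need a private guard, which is impossible. So more than h/4 guards are needed, and the gap exceeds k/8.

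Finally, normalize the fractional cover to a probability measure, and let ε be the reciprocal of its original weight. Every ε-net of vertices then guards the polygon, so it has more than k/(8ε) points. ∎
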